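\documentclass[12pt,a4paper,leqno]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newlist{conditions}{enumerate}{1}
\setlist[conditions]{label=\normalfont(\alph*)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PB}{\mathbb{P}}
\newcommand{\SB}{\mathbb{S}}
\newcommand{\sch}[1]{\mathbf{#1}}
\newcommand{\Mot}{\mathsf{M}}
\newcommand{\Halg}{H_{\mathrm{alg}}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\res}{\operatorname{res}}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
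\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{assertion}{Assertion}

\title{\bf Algebraic cohomology classes\\ and Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, from Hilbert schemes of points, a classifying space for the
algebraic cohomology classes of real algebraic varieties. It yields a
topological characterization of the groups of algebraic classes of degree
at most $n/2$ that occur on the algebraic models of a closed connected
$n$-manifold. We also prove that the Hodge conjecture is equivalent to a
criterion for the existence of nontrivial algebraic vector bundles on real
algebraic varieties diffeomorphic to spheres.
\end{abstract}

\noindent\textbf{Key words.} Real algebraic variety, algebraic cohomology
class, algebraic model, algebraic vector bundle, Hilbert scheme, Hodge
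conjecture.

\smallskip
\noindent\textbf{Mathematics subject classification (2020).} 14P25, 14C25,
14C05, 14F42, 14C30.

\tableofcontents

\section{Introduction and main results}\label{sec-1}

Algebraic cohomology classes control much of the comparison between
algebraic and topological objects on a real algebraic variety. Kucharz and
Kurdyka \cite{KK}, for instance, use them to detect vector bundles with no
stratified-algebraic structure. Bundles are easier to handle than classes,
because they are pulled back from Grassmannians, whose homology is entirely
algebraic. We show that Hilbert schemes of points play the same role for
algebraic classes, and we apply this to algebraic models of smooth
manifolds.

Real algebraic varieties are affine in the sense of \cite{BCR}, and we
follow the terminology of \cite{KK}. Boldface letters denote
quasi-projective schemes over $\R$, and we write $X=\sch X(\R)$. Every
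compact nonsingular real algebraic variety $X$ has a
\emph{complexification}, that is, a smooth projective $\sch X$ with Zariski
dense real locus $X$. Homology and cohomology have coefficients in $\Z/2$
when no others are shown. For $\sch X$ smooth, let
\[
\cl\colon \CH^k(\sch X)\to H^k(X)
\]
be the Borel--Haefliger map. It commutes with products, pullbacks and
proper pushforwards, cf.\ \cite[Section~1.6]{BW}. For $\sch X$ projective,
its image is the group $\Halg^k(X)$ of \emph{algebraic} classes. Their
Poincar\'e duals are the algebraic homology classes. The Stiefel--Whitney
classes of $X$ are algebraic, and regular maps pull algebraic classes back
to algebraic classes.

We now define the classifying space. Set $\Pi_a=(\PB^a)^a$, and let $o$ be
its point with all components $(1:0:\cdots:0)$. Let $\sch W(a,d,m)$ be the
open part of the Hilbert scheme of $\Pi_a\times\A^d\times\A^m$ that
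parametrizes finite local complete intersections of length $d$. Such
subschemes are unobstructed and smoothable, so $\sch W(a,d,m)$ is smooth
and irreducible. The standard inclusions $\Pi_a\subseteq\Pi_{a+1}$, which
preserve $o$, and $\A^m\subseteq\A^{m+1}$ raise $a$ and $m$. Adding the
point $(o,(0,\ldots,0,1),0)$ of $\Pi_a\times\A^{d+1}\times\A^m$ raises
$d$. These three closed embeddings commute. We set
\[
\sch W_i=\sch W(i,i,i),\qquad W=\bigcup_{i\geq1}W_i,
\]
and give $W$ the direct limit topology. A regular (resp.\
stratified-regular) map into $W$ is such a map into some $W_i$. In
Section~\ref{sec-3} we define tautological classes $\theta_k$ in $H^k(W)$.

\begin{theorem}\label{th-1-1}
Let $X$ be a compact nonsingular real algebraic variety and let $k\geq1$.
For a class $u$ in $H^k(X)$, the following conditions are equivalent:
\begin{conditions}
\item The class $u$ is algebraic.
\item $u=f^*(\theta_k)$ for some regular map $f\colon X\to W$.
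\item $u$ belongs to $f^*(H^k(W))$ for some regular map $f\colon X\to W$.
\end{conditions}
\end{theorem}

In \cite[Section~7]{KK}, a class on an arbitrary real algebraic variety is
called \emph{stratified-algebraic} if it is the pullback, under a
stratified-regular map, of an algebraic class on some compact nonsingular
variety. One target now suffices, with no condition on the class.

\begin{corollary}\label{cor-1-2}
A cohomology class of positive degree on a real algebraic variety $X$ is
stratified-algebraic if and only if it belongs to $f^*(H^*(W))$ for some
stratified-regular map $f\colon X\to W$.
\end{corollary}

Let $M$ be a closed connected smooth manifold of dimension $n\geq1$. An
\emph{algebraic model} of $M$ is a nonsingular real algebraic variety $X$
with a diffeomorphism $\varphi\colon X\to M$. Models exist by the
Nash--Tognoli theorem, and one would like to know which subgroups of
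$H^k(M)$ correspond to $\Halg^k(X)$ for some model. Bochnak and Kucharz
\cite{BK} treated the case $k=1$. Benedetti and Ded\`o \cite{BD} found
classes of degree $2$ that are algebraic on no model. Kucharz
\cite{K02,K08,K09} obtained realization theorems in higher degrees, under
additional assumptions on $M$ or on the subgroups. The condition needed in
general is the following purely topological one.

\begin{definition}\label{def-1-3}
A subring $A$ of $H^*(M)$ is \emph{characteristic} if there are continuous
maps $f_1,\ldots,f_r\colon M\to W$ such that $A$ is generated by the
subrings $f_\nu^*(H^*(W))$ and the Stiefel--Whitney classes of $M$. We
write $A^k=A\cap H^k(M)$.
\end{definition}

\begin{theorem}\label{th-1-4}
For subgroups $B^k\subseteq H^k(M)$, where $0\leq k\leq n/2$, the following
conditions are equivalent:
\begin{conditions}
\item There is an algebraic model $(X,\varphi)$ of $M$ with
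$\Halg^k(X)=\varphi^*(B^k)$ for all $k\leq n/2$.
\item There is a characteristic subring $A$ with $A^k=B^k$ for all
$k\leq n/2$.
\end{conditions}
Given $A$ as in \textup{(b)}, the model in \textup{(a)} can be chosen so
that all of $\varphi^*(A)$ is algebraic.
\end{theorem}

Our method gives no upper bound for $\Halg^k(X)$ when $n/2<k<n$, and we do
not settle the problem in those degrees. The restriction disappears if $M$
is multiplied by a sphere.

\begin{corollary}\label{cor-1-5}
A graded subring $A$ of $H^*(M)$ is characteristic if and only if
$M\times\SB^{n+1}$ has an algebraic model whose algebraic classes of degree
at most $n$ are exactly the pullbacks of the classes in $A$.
\end{corollary}

\begin{example}\label{ex-1-6}
Let $V$ be a compact nonsingular variety with $\Halg^*(V)=H^*(V)$, and let
$f\colon M\to V$ be continuous. By Theorem~\ref{th-1-1} for $V$, the ring
generated by $f^*(H^*(V))$ and the Stiefel--Whitney classes of $M$ is
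characteristic. With $V$ a product of Grassmannians, we obtain the rings
generated by the Stiefel--Whitney classes of any collection of vector
bundles containing the tangent bundle.
\end{example}

Theorem~\ref{th-1-4} allows the model to vary. For a fixed variety the
questions are of a different nature. If $X$ is diffeomorphic to a sphere,
then every vector bundle on $X$ has a stratified-algebraic structure, yet
all algebraic vector bundles on $X$ may be stably trivial, cf.\
\cite[Theorem~1.3, Example~1.4]{KK} and \cite{BBK}. Hodge theory suggests a
criterion for when this happens. We show that the criterion, for spheres
alone, has the full strength of the Hodge conjecture.

\begin{theorem}\label{th-1-7}
The following statements are equivalent:
\begin{conditions}
\item The Hodge conjecture holds for all smooth complex projective
varieties.
\item Let $X$ be a nonsingular real algebraic variety diffeomorphic to
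$\SB^{2k}$, where $k\geq1$, and let $\sch X$ be a complexification of $X$.
If some Hodge class in $H^{2k}(\sch X(\C);\Q)$ has nonzero restriction to
$X$, then $X$ carries an algebraic $\C$-vector bundle that is not
topologically stably trivial.
\end{conditions}
\end{theorem}

In Section~\ref{sec-2} we show that algebraic cobordism classes come from
products of projective spaces after a birational modification. In
Section~\ref{sec-3} we combine this with theorems of Elmanto, Hoyois, Khan,
Sosnilo and Yakerson \cite{EHKSY} and of Koll\'ar and Voisin \cite{KV} to
prove Theorem~\ref{th-1-1}. That the homology of $W$ should be algebraic is
suggested by Wilson's theorem \cite{Wi}, its Real analogue \cite{HH} and
Hopkins' motivic Wilson space hypothesis. Theorem~\ref{th-1-4} is proved in
Section~\ref{sec-4} and Theorem~\ref{th-1-7} in Section~\ref{sec-5}. Both
proofs use generic complete intersections, a method that goes back to
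\cite{BBK,BK}. Other obstructions coming from complexifications are
developed by Banecki \cite{Ba}.

\section{Cycles and birational modifications}\label{sec-2}

In this section $\sch X$ is smooth, projective and irreducible. A
\emph{modification} of $\sch X$ is a birational morphism
$\sch X'\to\sch X$ from a scheme of the same kind. A class in
$\CH^*(\sch X)$, or in the algebraic cobordism ring $\Omega^*(\sch X)$ of
\cite{LM}, is \emph{split} if on some modification it becomes a polynomial
in first Chern classes of line bundles. The coefficients lie in $\Z$ or in
the Lazard ring $\mathbb L$, respectively. Any two modifications are
dominated by a third one, so the split classes form a subring. A class that
becomes split on a modification is split.

The next two results are close in spirit to Vishik's theorem that
operations on $\Omega^*$ are determined on products of projective spaces
\cite{Vi}.

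\begin{lemma}\label{lem-2-1}
Every class in $\CH^*(\sch X)$ is split.
\end{lemma}

\begin{proof}
We use induction on $n=\dim\sch X$. On a suitable modification, a class of
positive codimension is supported on a simple normal crossing divisor. It
is therefore enough to prove the following, for all $\sch X$ of dimension
$n$.

\begin{assertion}
Let $\iota\colon\sch D\to\sch X$ be the inclusion of a smooth irreducible
divisor, let $p\colon\sch D\to\sch C$ be a morphism into a smooth
projective scheme, and let $c$ be in $\CH^*(\sch C)$. Then $\iota_*p^*c$ is
split.
\end{assertion}

We argue by a second induction, on $\dim p(\sch D)$. Since
$\dim p(\sch D)<n$, there is a resolution $\sch C'\to p(\sch D)$ on which
$c$ is a polynomial in the first Chern classes of line bundles $L_\nu$.
Choose a dense open subset $\sch C^0$ of $p(\sch D)$ over which the
resolution is an isomorphism and all $L_\nu$ are trivial. Set
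$\Sigma=\sch D\setminus p^{-1}(\sch C^0)$. By Hironaka's theorem, there is
a modification $\pi\colon\sch X'\to\sch X$, which is an isomorphism outside
$\Sigma$, with the following properties:
\begin{itemize}
\item $\pi^*\sch D=\sch D_0+\sum_{\mu\geq1}m_\mu\sch D_\mu$ has simple
normal crossing support, where $\sch D_0$ is the strict transform;
\item $\pi^{-1}(\Sigma)$ is the union of the $\sch D_\mu$ with $\mu\geq1$;
\item the rational map from $\sch D_0$ to $\sch C'$ is a morphism.
\end{itemize}
On $\sch D_0$, each $L_\nu$ is given by a combination of components of the
intersections $\sch D_0\cap\sch D_\mu$. Blow up these components in
$\sch X'$, one after another. This preserves $\sch D_0$ and the three
properties, and makes the class of each component the restriction of a
divisor class. Hence we may assume that the pullbacks of the $L_\nu$ to
$\sch D_0$ extend to $\sch X'$.

Let $\iota_\mu\colon\sch D_\mu\to\sch X'$ and
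$p_\mu\colon\sch D_\mu\to\sch C$ be the obvious morphisms. Since $\sch D$
is smooth, $p^*c$ acts on the Chow groups of all schemes over $\sch D$, and
this action commutes with the refined Gysin map of $\pi$, cf.\
\cite[Chapter~17]{Fu}. Thus
\[
\pi^*\iota_*p^*c=\iota_{0*}p_0^*c+\sum_{\mu\geq1}m_\mu\,\iota_{\mu*}p_\mu^*c .
\]
By the projection formula, the first term is a polynomial in divisor
classes. For $\mu\geq1$ the image of $p_\mu$ lies in
$p(\sch D)\setminus\sch C^0$, so the other terms are split by the second
induction. They are absent if $\dim p(\sch D)=0$.
\end{proof}

\begin{proposition}\label{prop-2-2}
For any classes $a_1,\ldots,a_s$ in $\Omega^*(\sch X)$, there are a
modification $\pi\colon\sch X'\to\sch X$ and a morphism
$g\colon\sch X'\to\sch Q$ into a product of projective spaces such that
every $\pi^*a_\nu$ belongs to $g^*\Omega^*(\sch Q)$.
\end{proposition}

\begin{proof}
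Recall that $\CH^*=\Omega^*\otimes_{\mathbb L}\Z$, cf.\
\cite[Theorem~1.2.19]{LM}. By Lemma~\ref{lem-2-1}, a class in
$\Omega^q(\sch X)$ becomes, on a modification, the sum of a split class and
an $\mathbb L$-linear combination of classes of degree greater than $q$.
Since $\Omega^q$ vanishes for $q>\dim\sch X$, descending induction on $q$
shows that all classes are split. The finitely many line bundles involved
are differences of very ample ones, and these define $g$.
\end{proof}

\section{Hilbert schemes of points}\label{sec-3}

For a smooth scheme $\sch T$ over $\R$, let $\Mot(\sch T)$ be its motive in
Voevodsky's category of effective motives with coefficients in $\Z/2$. We
use the following standard facts, cf.\ \cite{MVW}.
\begin{itemize}
\item The objects $\Mot(\sch T)$ are compact.
\item The functor $\Mot$ extends to presheaves of spaces on smooth schemes
and preserves homotopy colimits. It inverts motivic equivalences, as well
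as maps that induce isomorphisms on the homology of all Zariski stalks.
\item If $\sch V$ is smooth, projective and irreducible, then the morphisms
$\Mot(\sch T)\to\Mot(\sch V)$ form the group
$\CH^{\dim\sch V}(\sch T\times\sch V)/2$. A morphism of schemes corresponds
to its graph.
\item \'Etale cohomology with coefficients in $\Z/2$ is a functor on
motives.
\end{itemize}

Let $G=\operatorname{Gal}(\C/\R)$. The \'etale cohomology of $\sch T$ is
the equivariant cohomology $H^*_G(\sch T(\C))$. Restriction to the real
locus and the K\"unneth formula give natural maps
\[
\res_k\colon H^r_G(\sch T(\C))\to H^r(T\times BG)\to H^k(T),\qquad k\leq r .
\]
They are surjective for $r\geq2\dim\sch T$, because $G$ acts freely outside
$T$. For $r=2k$, the map $\res_k$ sends the equivariant class of a cycle
$z$ of codimension $k$ to $\cl(z)$, cf.\ \cite[Theorem~1.18]{BW}.

Fix $i\geq1$. Let $h(\sch T)$ be the groupoid of finite flat
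$\sch T$-schemes whose fibers are local complete intersections, equipped
with a morphism into $\Pi_i$. Disjoint union makes $h$ a presheaf of
$E_\infty$-monoids. Let $h^{\mathrm{gp}}$ be its group completion.

\begin{theorem}[{\cite[Section~3.4]{EHKSY}}]\label{th-3-1}
The presheaf $h^{\mathrm{gp}}$ is motivically equivalent to the infinite
$\PB^1$-loop space $F$ of the spectrum $\MGL\wedge(\Pi_i)_+$.
\end{theorem}

We have $\MGL^{2q,q}=\Omega^q$ by \cite{Le,Ho}. In view of the projective
bundle formula, the set $[\sch T,F]$ of morphisms in the motivic homotopy
category is thus a finite product of groups $\Omega^q(\sch T)$, naturally
in $\sch T$.

The next lemma adapts arguments of \cite[Section~3.5]{EHKSY} and
\cite{BEHKSY}.

\begin{lemma}\label{lem-3-2}
There is an element $\kappa$ of $[\sch W_i,F]$ such that the canonical
morphism $\Mot(\sch W_i)\to\colim_l\Mot(\sch W_l)$ factors through
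$\Mot(\kappa)$.
\end{lemma}

\begin{proof}
Let $h_d\subseteq h$ consist of the schemes of degree $d$. We first check
that
\[
\colim_m\sch W(i,d,m)\to h_d
\]
is a motivic equivalence. Its fiber over a scheme $\sch Z\to\sch T$, with
$\sch T$ affine, consists of the finite lists of functions on $\sch Z$
that, together with the map into $\Pi_i$, embed every fiber of $\sch Z$.
Such a list over $\sch T\times\partial\Delta^q$ extends to one over the
algebraic simplex $\sch T\times\Delta^q$. Indeed, extend its members
arbitrarily, and append generators of $\mathcal O(\sch Z)$ multiplied by
the equation of $\partial\Delta^q$. Hence the fibers are
$\A^1$-contractible on affine schemes, as required.

Let $1$ be the point $o$, regarded as a section of $h_1$.

\begin{assertion}
If $R$ is a local ring of a smooth scheme, then for each $\sch Z$ in $h(R)$
there is $\sch Z'$ in $h(R)$ such that $\sch Z\sqcup\sch Z'$ is joined to a
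multiple of $1$ by $\A^1$-homotopies.
\end{assertion}

Since $\sch Z$ is semilocal, its image in $\Pi_i$ lies in an affine chart
containing $o$. So we may assume that $\sch Z$ is mapped to $o$. Embed
$\sch Z$ in $\A^m_R$ with ideal $I$, and let $f_1,\ldots,f_m$ represent a
basis of $I/I^2$. The ideal $I$ contains a monic polynomial in each
variable $x_\nu$. Adding a high power of it to $f_\nu$, we arrange that the
leading form of $f_\nu$ is a power of $x_\nu$. The equations
$f_1=\cdots=f_m=0$ then define a finite flat complete intersection
$\sch Z\sqcup\sch Z'$. Now deform each $f_\nu$ linearly to a monic real
polynomial in $x_\nu$ of the same degree with distinct real roots. The
leading forms do not change, and the Assertion follows.

Let $h_\infty$ be the telescope of the map $h\to h$ that adds $1$. By the
Assertion and the group completion theorem \cite{MS}, the map
$h_\infty\to h^{\mathrm{gp}}$ is a homology equivalence on the Zariski
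stalks of the $\A^1$-singular constructions. Thus
$\Mot(h_\infty)\cong\Mot(F)$ by Theorem~\ref{th-3-1}. The decomposition by
degree shows that
\[
\colim_d\Mot(h_d)=\colim_{d,m}\Mot(\sch W(i,d,m))
\]
is a direct summand of $\Mot(h_\infty)$, and this summand maps to
$\colim_l\Mot(\sch W_l)$. We take for $\kappa$ the composite
$\sch W_i\to\colim_dh_d\to h_\infty\to F$.
\end{proof}

For each $l$, fix a smooth projective compactification $\sch V_l$ of
$\sch W_l$.

\begin{proposition}\label{prop-3-3}
For every $i$ and every sufficiently large $l$, the following hold:
\begin{conditions}
\item The restriction to $W_i$ of any class in $H^*(W_l)$ extends to an
algebraic class on $V_i$.
\item The image of $H_*(W_i)\to H_*(V_l)$ consists of algebraic classes.
\end{conditions}
\end{proposition}

\begin{proof}
The restriction $\Omega^*(\sch V_i)\to\Omega^*(\sch W_i)$ is surjective
\cite[Theorem~3.2.7]{LM}, so $\kappa$ extends to an element $\bar\kappa$ of
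$[\sch V_i,F]$. By Proposition~\ref{prop-2-2}, there is a modification
$\pi\colon\sch V'\to\sch V_i$ such that $\bar\kappa\circ\pi$ factors
through a morphism $g\colon\sch V'\to\sch Q$ into a product of projective
spaces. Lemma~\ref{lem-3-2} and compactness give, for all large $l$,
morphisms
\[
\alpha\colon\Mot(\sch V_i)\to\Mot(\sch W_l),\qquad
\beta\colon\Mot(\sch Q)\to\Mot(\sch W_l)
\]
such that $\alpha\circ\Mot(\pi)=\beta\circ\Mot(g)$, and the restriction of
$\alpha$ to $\Mot(\sch W_i)$ is induced by the inclusion
$\sch W_i\subseteq\sch W_l$.

Let $v$ be in $H^k(W_l)$. Write $v=\res_k(c)$, where $c$ is an equivariant
class of large degree, and set $\bar v=\res_k(\alpha^*c)$. The classes
$\bar v$ and $v$ agree on $W_i$. Since all the cohomology of $Q$ is
algebraic, the class
\[
\pi^*\bar v=g^*\res_k(\beta^*c)
\]
is algebraic. As $\pi$ is birational, $\bar v=\pi_*\pi^*\bar v$ is
algebraic too. This proves (a).

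The morphism $\Mot(\pi)$ has a right inverse, given by the transposed graph
of $\pi$. Hence $\alpha$ factors through $\Mot(\sch Q)$, which is a finite
sum of Tate motives $\Z/2(q)[2q]$. The composite
$\Mot(\sch V_i)\to\Mot(\sch V_l)$ is therefore a cycle of the form
$\sum y_\nu\times z_\nu$. Its restriction to $\sch W_i\times\sch V_l$ is the
graph of the inclusion. So the class of the real graph in
$H^*(W_i\times V_l)$ is $\sum\cl(y_\nu)\times\cl(z_\nu)$. The image of a
class $x$ in $H_*(W_i)$ is then Poincar\'e dual to
$\sum\langle\cl(y_\nu),x\rangle\cl(z_\nu)$, which proves (b).
\end{proof}

Each $H^*(W_i)$ is finite, and every compact subset of $W$ lies in some
$W_i$. Hence $H^*(W)=\varprojlim H^*(W_i)$. Moreover, for $l$ large,
$H^*(W)$ and $H^*(W_l)$ have the same image in $H^*(W_i)$.

Let $1\leq k\leq i$, let $p$ be the projection of the universal family onto
$\sch W_i$, and let $t_1,\ldots,t_k$ be the hyperplane classes of the first
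$k$ factors of $\Pi_i$. Since $p$ is finite and flat, the formation of
$p_*(t_1\cdots t_k)$ commutes with pullback to smooth schemes. Adding a
constant point does not change this class. Consequently, the classes
$\cl(p_*(t_1\cdots t_k))$ define an element $\theta_k$ of $H^k(W)$.

\begin{theorem}[{\cite[Theorem~1.6]{KV}}]\label{th-3-4}
Let $\sch X$ be a smooth projective variety over a field of characteristic
zero. The group $\CH^*(\sch X)$ is generated by the pushforwards of
products of divisor classes under flat morphisms $\sch Y\to\sch X$ with
$\sch Y$ smooth and projective.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th-1-1}]
Clearly (b) implies (c), and (c) implies (a) by
Proposition~\ref{prop-3-3}(a).

Suppose that (a) holds. The irreducible components of $X$ are disjoint, so
we may assume that $X$ is irreducible. Let $\sch X$ be a complexification.
By Theorem~\ref{th-3-4}, $u$ is a sum of classes
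$\cl(p_*(D_1\cdots D_{e+k}))$, where $p\colon\sch Y\to\sch X$ is flat of
relative dimension $e$. By multilinearity, the divisors $D_\nu$ can be
taken very ample.

Fix an odd integer $t>\dim\sch X$. Containing a given subvariety of
positive dimension imposes at least $t+1$ conditions on the hypersurfaces
of degree $t$. If $e>0$, a general member of $|tD_{e+k}|$ is thus smooth
and contains no component of any fiber of $p$, cf.\
\cite[Lemma~3.1]{KrV}. Replacing $\sch Y$ by this member lowers $e$ and
does not change the class modulo $2$. Hence we may assume that $e=0$ for
every summand. Taking the disjoint union, we obtain
\[
u=\cl(p_*(D_1\cdots D_k)),
\]
where $p\colon\sch Y\to\sch X$ is finite and flat and $\sch Y$ is smooth.
The fibers of $p$ are local complete intersections.

Let $\sch U$ be an affine open subset of $\sch X$ containing $X$, and embed
$p^{-1}(\sch U)$ in $\sch U\times\A^m$. The divisors $D_\nu$ define a
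morphism $\sch Y\to(\PB^a)^k\subseteq\Pi_a$ for $a$ large. These data give
a morphism $\sch U\to\sch W(a,d,m)$, where $d=\deg p$. The induced regular
map $f\colon X\to W$ satisfies $f^*(\theta_k)=u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-1-2}]
The condition is necessary by Theorem~\ref{th-1-1} and sufficient by
Proposition~\ref{prop-3-3}(a).
\end{proof}

\section{Algebraic models with prescribed algebraic classes}\label{sec-4}

As before, $M$ is a closed connected smooth manifold of dimension $n\geq1$.
We use the following form of the Nash--Tognoli theorem, cf.\
\cite[Theorem~2.8.4]{AK}. Let a smooth map from a closed manifold into a
nonsingular real algebraic variety be bordant to a regular map from a
compact nonsingular variety. Then it can be approximated by a regular map
on some algebraic model of the manifold.

The next lemma is known, cf.\ \cite{IS}. We include the short proof.

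\begin{lemma}\label{lem-4-1}
Let $V$ be a compact nonsingular real algebraic variety and let
$f\colon M\to V$ be continuous. If $f_*(H_*(M))$ consists of algebraic
classes, then $f$ is bordant to a regular map.
\end{lemma}

\begin{proof}
Choose a homogeneous basis of $H_*(V)$ that contains a basis of the
algebraic classes. Represent its elements by maps $g_\nu\colon Z_\nu\to V$
from closed manifolds, with $g_\nu$ regular for the algebraic elements. By
Thom's theorem, $f$ is bordant to a sum of maps
$N_\nu\times Z_\nu\to Z_\nu\to V$, and the $N_\nu$ can be taken to be
nonsingular varieties. It suffices to show that $N_\nu$ bounds for every
nonalgebraic basis element.

Suppose not, and let $d$ be the least dimension of such an $N_\nu$ that
does not bound. For a monomial $w$ of degree $d$ in the Stiefel--Whitney
classes, $g_*(w(Z)\cap[Z])$ is a bordism invariant of a map
$g\colon Z\to V$. This invariant is algebraic for $f$ and for regular maps.
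Hence
\[
\sum\langle w(N_\nu),[N_\nu]\rangle\,g_{\nu*}[Z_\nu]
\]
is algebraic, the sum being over the nonalgebraic elements with
$\dim N_\nu=d$. So all Stiefel--Whitney numbers of these $N_\nu$ vanish, a
contradiction.
\end{proof}

\begin{lemma}\label{lem-4-2}
Let $\sch P$ be smooth, projective and irreducible. Let $\mathcal L$ and
$\mathcal A$ be line bundles on $\sch P$, with $\mathcal A$ very ample.
Assume that $M\subseteq P$ is the zero locus of a smooth section of
$\mathcal L^{\oplus c}|_P$, $c\geq1$, transverse to the zero section. Then
there is a smooth complete intersection $\sch X\subseteq\sch P$ of $c$ very
ample divisors, in linear systems of the form
$|\mathcal L\otimes\mathcal A^{2t}|$, such that:
\begin{conditions}
\item $X$ is the image of $M$ under an arbitrarily small isotopy of $P$.
\item $H^q(\sch P(\C),\sch X(\C);\Z)$ is zero for $q\leq n$ and torsion
free for $q=n+1$.
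\item Every Hodge class in $H^n(\sch X(\C);\Q)$ is the restriction of a
class on $\sch P(\C)$.
\end{conditions}
\end{lemma}

\begin{proof}
Let $\sigma$ be the sum of the squares of a basis of the sections of
$\mathcal A$. The sections of $\mathcal L\otimes\mathcal A^{2t}$, divided
by $\sigma^t$, form an increasing sequence of spaces of sections of
$\mathcal L|_P$. By the Stone--Weierstrass theorem with derivatives, their
union is dense in the $\mathcal C^\infty$ topology. Hence, for all large
degrees, (a) holds when each of the $c$ equations lies in a certain
nonempty open set.

Choose the first $c-1$ equations general, so that they define a smooth
$\sch Y$ of dimension $n+1$. Then (b) holds by the Lefschetz hyperplane
theorem for every smooth choice of $\sch X\subseteq\sch Y$. If the last
degree is large, the vanishing cohomology of $\sch X$ has a nonzero part of
type $(n,0)$. Since the monodromy acts on it irreducibly, (c) holds outside
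a countable union of proper algebraic subsets of the space of equations.
This is the Noether--Lefschetz argument, cf.\ \cite[Chapter~3]{Vo}. By
Baire's theorem, such a union contains no nonempty open set of real
equations.
\end{proof}

\begin{proposition}\label{prop-4-3}
Let $f\colon M\to V$ be as in Lemma~\ref{lem-4-1}, with $f_*(H_*(M))$
algebraic. Assume that the tangent bundle of $M$ is the pullback of a
vector bundle on $V$. Then there are an algebraic model $(X,\varphi)$ of
$M$ and a regular map $g\colon X\to V$, arbitrarily close to
$f\circ\varphi$, such that
\[
\Halg^k(X)\subseteq\varphi^*f^*(H^k(V))\quad\text{for }k\leq n/2 .
\]
\end{proposition}

\begin{proof}
We may assume that $f$ is smooth. Let $V_0$ be the connected component of
$V$ containing $f(M)$, let $c=n+2$, and let $L$ be the hyperplane bundle on
$\PB^c(\R)$. Identify $M$ with the submanifold $M\times\{\mathrm{point}\}$
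of $P_0=M\times\PB^c(\R)$. It is the transverse zero locus of a section of
$L^{\oplus c}$.

The stable tangent bundle of $P_0$ is pulled back from
$V_0\times\PB^c(\R)$, and $\dim P_0=2n+2$. By surgeries on spheres of
dimension at most $n$, we can therefore replace $f\times\mathrm{id}$ by an
$(n+1)$-connected map
\[
\psi\colon P\to V_0\times\PB^c(\R),
\]
cf.\ \cite[Theorem~1.2]{Wa}. The spheres can be chosen disjoint from $M$,
so that $M\subseteq P$ and $\psi|_M$ is unchanged. The handles attached have
index less than $c$. Hence the section of $L^{\oplus c}$ extends over them
without zeros, and $M$ is still a transverse zero locus in $P$. For
$k\leq n$, the image of $H^k(P)\to H^k(M)$ is $f^*(H^k(V))$.

By Lemma~\ref{lem-4-1}, $\psi$ is bordant in $V\times\PB^c(\R)$ to a
regular map. So, after an approximation, $P$ is a nonsingular real
algebraic variety and $\psi$ is regular. The pullback of $L$ extends to a
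line bundle $\mathcal L$ on a complexification $\sch P$ of $P$. Let
$\sch X$ be given by Lemma~\ref{lem-4-2}, let $\varphi\colon X\to M$ come
from the small isotopy, and let $g$ be the first component of $\psi|_X$.

Let $z$ be a cycle of codimension $k\leq n/2$ on $\sch X$, with equivariant
class $\gamma$ in $H^{2k}_G(\sch X(\C))$. By (b) and (c) of
Lemma~\ref{lem-4-2}, the class of $z$ in $H^{2k}(\sch X(\C);\Z)$ has zero
coboundary in the pair $(\sch P(\C),\sch X(\C))$. This pair has no
cohomology modulo $2$ in degrees at most $2k$. Hence the map
\[
H^{2k+1}_G(\sch P(\C),\sch X(\C))\to H^{2k+1}(\sch P(\C),\sch X(\C))
\]
is injective, and the coboundary of $\gamma$ vanishes. Thus $\gamma$
extends to a class $\gamma'$ in $H^{2k}_G(\sch P(\C))$. It follows that
$\cl(z)=\res_k(\gamma)$ is the restriction of the class $\res_k(\gamma')$
in $H^k(P)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-1-4}]
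By Theorem~\ref{th-1-1}, the ring $\Halg^*(X)$ of any model $X$ is a
characteristic subring of $H^*(X)$. So (a) implies (b).

Let $A$ be a characteristic subring, defined by maps
$f_1,\ldots,f_r\colon M\to W_i$. Choose $l$ so large that
Proposition~\ref{prop-3-3} holds and that $H^*(W_l)$ and $H^*(W)$ have the
same image in $H^*(W_i)$. Let $\tau\colon M\to\mathbb G$ be a map into a
real Grassmannian that classifies the tangent bundle, and set
\[
f=(f_1,\ldots,f_r,\tau)\colon M\to V=(V_l)^r\times\mathbb G .
\]
Then $f^*(H^*(V))\subseteq A$. All the homology of $\mathbb G$ is
algebraic. Hence, by Proposition~\ref{prop-3-3}(b) and the K\"unneth
formula, $f_*(H_*(M))$ is algebraic. Proposition~\ref{prop-4-3} provides a
model $(X,\varphi)$ with $\Halg^k(X)\subseteq\varphi^*(A^k)$ for
$k\leq n/2$, and a regular map $g\colon X\to V$ close to $f\circ\varphi$.

If $g$ is close enough, its component $g_\nu$ has values in the open subset
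$W_l$ of $V_l$ and is homotopic there to $f_\nu\circ\varphi$. By
Theorem~\ref{th-1-1}, the ring $\varphi^*f_\nu^*(H^*(W))=g_\nu^*(H^*(W))$
consists of algebraic classes. The Stiefel--Whitney classes of $X$ are also
algebraic. Thus $\varphi^*(A)\subseteq\Halg^*(X)$, which proves (a) and the
last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-1-5}]
Restriction to $M\times\{\mathrm{point}\}$ identifies
$H^k(M\times\SB^{n+1})$ with $H^k(M)$ for $k\leq n$. Both this restriction
and the pullback under the projection onto $M$ preserve characteristic
subrings. Now apply Theorem~\ref{th-1-4} to $M\times\SB^{n+1}$.
\end{proof}

\section{Algebraic spheres and the Hodge conjecture}\label{sec-5}

In this section, cohomology has rational coefficients. A class on a complex
projective variety is called algebraic if it is a rational combination of
classes of subvarieties. We begin with the well-known reduction of the
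Hodge conjecture to the middle degree, cf.\ \cite{Th}, in the form that we
need.

\begin{lemma}\label{lem-5-1}
If the Hodge conjecture is false, then there are a smooth connected complex
projective variety $Y$ of even dimension $d>0$ and a Hodge class $\alpha$
in $H^d(Y)$ such that $\alpha^2\neq0$ and $\alpha z=0$ for every algebraic
class $z$ of positive degree.
\end{lemma}

\begin{proof}
Let $Y$ be a counterexample of least dimension $d$, with hyperplane class
$t$ and smooth hyperplane section $D$. We check that every Hodge class
$\gamma$ of degree $2p\neq d$ is algebraic.

If $2p>d$, then $\gamma=t\gamma'$ for a Hodge class $\gamma'$, by the hard
Lefschetz theorem. So $\gamma$ is the pushforward of the algebraic class
$\gamma'|_D$.

For $2p<d$ we use induction on $p$. Take a Lefschetz pencil containing $D$,
with base locus $B$. The class $\gamma$ is algebraic on each smooth member.
Since the relative Hilbert scheme has countably many components, $\gamma|_D$
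is the restriction of an algebraic class on the blowup of $Y$ along $B$.
Thus $\gamma|_D$ is the sum of $z|_D$ and the pushforward of $z'$, where
$z$ is algebraic on $Y$ and $z'$ is algebraic of degree $2p-2$ on $B$. By
the Lefschetz hyperplane theorem, $z'=\gamma'|_B$ for a Hodge class
$\gamma'$, and then $\gamma=z+t\gamma'$. The class $\gamma'$ is algebraic
by induction.

Hence the conjecture fails in degree $d$. The cup product pairing is
perfect on Hodge classes, so some Hodge class $\alpha\neq0$ of degree $d$
is orthogonal to all algebraic classes. Let $z$ be algebraic of positive
degree. Then $\alpha z$ is orthogonal to all Hodge classes of complementary
degree, these being algebraic, and so $\alpha z=0$. In particular $\alpha$
is primitive, and $\alpha^2\neq0$ by the Hodge--Riemann relations.
\end{proof}

\begin{lemma}\label{lem-5-2}
If the Hodge conjecture is false, then there are a simply connected smooth
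complex projective variety $Z$ of dimension $N$, a very ample class
$\omega$, a Hodge class $\eta$ of degree $n=2k\leq N$, and a continuous map
$f\colon\SB^n\to Z$ such that:
\begin{conditions}
\item $\eta$ is orthogonal to all algebraic classes.
\item $\eta\,\omega^{N-n+1}=0$ and $\eta^2\omega^{N-n}\neq0$.
\item $f_*[\SB^n]$ is Poincar\'e dual to a nonzero multiple of
$\eta\,\omega^{N-n}$.
\end{conditions}
\end{lemma}

\begin{proof}
Let $Y$ and $\alpha$ be as in Lemma~\ref{lem-5-1}, and set $n=d+2$. Embed
$Y$ in $\PB^N(\C)$ with codimension $r\geq2$, so that $N-n=r-2$. Let $Z$ be
the blowup of $\PB^N(\C)$ along $Y$. Let $j\colon E\to Z$ be the
exceptional divisor, let $\zeta=j^*[E]$, and let $t$ be the hyperplane
class. Classes on $Y$ are regarded as classes on $E$. We set
\[
\eta=j_*(\alpha),\qquad\omega=mt-[E],
\]
with $m$ large. The projection formula gives (a). Moreover $t\eta=0$, and
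hence $\eta\,\omega^s=\pm j_*(\alpha\zeta^s)$.

The space $H^*(Z)$ is spanned by the powers of $t$ and the classes
$j_*(a\zeta^q)$ with $a$ in $H^*(Y)$. Let $s_\nu$ be the Segre classes of
the normal bundle of $Y$. For $s\geq r-2$ we have
\[
\int_Z\eta\,\omega^s\,j_*(a\zeta^q)=\pm\int_E\alpha\,a\,\zeta^{s+q+1}
=\pm\int_Y\alpha\,a\,s_{s+q+2-r}.
\]
Since $\alpha s_\nu=0$ for $\nu>0$, this number vanishes unless $s=r-2$ and
$q=0$, in which case it is $\pm\int_Y\alpha a$. Together with (a), this
proves (b).

A product of two classes of positive degree on $Z$ is a combination of
multiples of $t$ and of classes $j_*(a\zeta^q)$ with $q\geq1$. So
$\eta\,\omega^{N-n}$ is orthogonal to all such products. The space $Z$ is
simply connected and formal \cite{DGMS}. For such a space, the image of the
rational Hurewicz map is the annihilator of the decomposable classes, as
one sees from the bigraded minimal model \cite{HS}. This gives $f$ as in
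(c).
\end{proof}

Regard $Z$ as a real algebraic variety $V$. It has a complexification
$\sch V$ with $\sch V(\C)=Z\times\bar Z$, in which $V$ is embedded by
$x\mapsto(x,\bar x)$. Set $P=V\times\PB^c(\R)$, let $L$ be the pullback to
$P$ of the hyperplane bundle, and set $e=2N+c-n$.

\begin{lemma}\label{lem-5-3}
If $c$ is large, then $L^{\oplus e}$ has a smooth section transverse to the
zero section whose zero locus $M$ is diffeomorphic to $\SB^n$ and
represents a nonzero multiple of the class of $f$ in $\pi_n(P)=\pi_n(V)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-5-2}, every algebraic class on $Z$ vanishes on
$f_*[\SB^n]$. In particular $c_k(f^*TZ)=0$, so $f^*TZ$ is stably trivial.
Hence $f$ defines an element of the bordism group of closed $n$-manifolds
$S$ mapped into $P$ and equipped with a stable isomorphism
$TS\oplus L^{\oplus e}\cong TP$. Rationally, this group is the $n$th
homology of $P$ with coefficients twisted by
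\[
w_1(TP)+e\,w_1(L)=(c+1+e)\,w_1(L)=w_1(L).
\]
That homology vanishes for $c>n$, so the element has finite order. Passing
to a connected sum of copies of $f$, we obtain a compact manifold $B$ with
boundary $M=\SB^n$, a map $B\to P$ extending a nonzero multiple of $f$, and
a stable isomorphism $TB\oplus L^{\oplus e}\cong TP$.

For $c$ large we may assume that $B$ is embedded in $P$. Attach to $B$ a
small open outer collar, and let $U$ be a tubular neighborhood of the
result, with normal bundle $\nu$ and normal coordinate $v$. As $e>n+2$, the
stable isomorphism gives an isomorphism $L^{\oplus e}|_U\cong\nu\oplus\R$,
and any two nowhere zero sections over $U$ are homotopic. As $e>c$, the
bundle $L^{\oplus e}$ has a nowhere zero section $s_0$ on $P$. After a
homotopy and a shrinking of $U$, we have $s_0=(0,1)$ on $U$.

Choose a smooth function $\tau$ on $U$, equal to $1$ outside a compact set,
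whose restriction to $\{v=0\}$ vanishes transversally exactly on $M$. Choose
a compactly supported smooth function $\lambda$ on $U$, equal to $1$ near
$\{\tau\leq0\}$. The section equal to $(\lambda v,\tau)$ on $U$ and to
$s_0$ elsewhere has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-1-7}]
Let $X$ be diffeomorphic to $\SB^{2k}$. A $\C$-vector bundle on $X$ is
stably trivial if and only if its $k$th Chern class vanishes. By
\cite{BBK}, cf.\ \cite[Section~8]{KK}, the $k$th Chern classes of the
algebraic $\C$-vector bundles on $X$ span the same subspace of $H^{2k}(X)$
as the restrictions of the algebraic classes on $\sch X(\C)$. Hence (a)
implies (b).

Suppose that (a) is false, and keep the notation of Lemmas~\ref{lem-5-2}
and~\ref{lem-5-3}. Set $\sch P=\sch V\times\PB^c$, so that
\[
\sch P(\C)=Z\times\bar Z\times\PB^c(\C).
\]
Let $\eta_1,\omega_1$ be the pullbacks of $\eta,\omega$ from the first
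factor, and let $\eta_2,\omega_2$ be their counterparts on the second
factor, with $\omega_2$ ample there. Let $\omega_3$ be the hyperplane class
of the third factor. We apply Lemma~\ref{lem-4-2} to $M\subseteq P$, with
$\mathcal L$ of class $\omega_3$ and $\mathcal A$ of class
$\omega_1+\omega_2+\omega_3$. The resulting variety $X$ is diffeomorphic to
$\SB^{2k}$ and has $\sch X$ as a complexification.

The class of $\sch X(\C)$ is a product of $e=(N-n)+N+c$ positive
combinations of $\omega_1,\omega_2,\omega_3$. By Lemma~\ref{lem-5-2}(b),
its product with $\eta_1$ is a positive multiple of
$\eta_1\omega_1^{N-n}\omega_2^N\omega_3^c$, and the symmetric statement
holds for $\eta_2$. On the other hand, since $X$ is a sphere, its homology
class in $\sch P(\C)$ is the sum of the classes of its projections to the
first two factors. Therefore Lemma~\ref{lem-5-2}(c) gives
\[
[X]=\eta'\cap[\sch X(\C)]\quad\text{in }H_n(\sch P(\C)),
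\]
where $\eta'$ is a rational combination of $\eta_1$ and $\eta_2$.

Let $z$ be an algebraic class of degree $n$ on $\sch X(\C)$. By
Lemma~\ref{lem-4-2}(c), it extends to $\sch P(\C)$, and so
\[
\langle z,[X]\rangle=\int_{\sch X(\C)}z\,\eta' .
\]
The right side is zero by Lemma~\ref{lem-5-2}(a), applied to the
pushforwards of $z$ to $Z$ and to $\bar Z$. Hence every algebraic
$\C$-vector bundle on $X$ is topologically stably trivial. However,
$\eta_1$ restricts to a Hodge class on $\sch X(\C)$, and
$\langle\eta_1,[X]\rangle$ is a nonzero multiple of
$\int_Z\eta^2\omega^{N-n}\neq0$. Thus (b) is false.
\end{proof}

\end{document}
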